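\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{glz}{Theorem (Guerra--Lamy--Zemas)}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\mc}{\mathcal}
\newcommand{\Mob}{\textup{M\"ob}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
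\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Stability of the M\"obius group and the dimension]
{Stability of the M\"obius group of the sphere\\ with optimal dependence on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq3$ and maps $u\colon\Sp^{n-1}\to\R^n$, we show that the conformal-isoperimetric deficit $\delta(u)$ and a conformally invariant gradient distance $d(u)$ to the M\"obius group satisfy
\[
\frac1{Cn}\,d(u)^2\leq\delta(u)\leq Cn\,d(u)^2 ,
\]
where $C$ is an absolute constant. Both powers of $n$ are optimal. This strengthens the stability theorem of Guerra, Lamy and Zemas, whose constant comes from a compactness argument, and shows that the best constant in their estimate is $(2\sqrt n+O(1))^{n-1}$. For sphere-valued maps of degree $\pm1$ the lower bound holds with a dimension-free constant. On the way we prove the Euclidean quantitative isoperimetric inequality with a constant of optimal order in the dimension.
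\end{abstract}

\maketitle

\section{Introduction}

This paper is about the rigidity of conformal maps of the sphere, and about how it depends on the dimension. Throughout, $n\geq3$, $m:=n-1$, $\Sp:=\Sp^{n-1}$, and $\sigma$ is the uniform probability measure on $\Sp$. A map $u\in W^{1,m}(\Sp;\R^n)$ is \emph{weakly conformal} if its tangential gradient $\nabla u$ is almost everywhere a multiple of a linear isometry. By Liouville's theorem, the weakly conformal maps $\Sp\to\Sp$ of degree $\pm1$ form the M\"obius group $\Mob(\Sp)$.

Among $\R^n$-valued maps, conformality alone is not rigid, and the M\"obius group is singled out by an isoperimetric inequality. For a linear map $X$ on an $m$-dimensional space let $|X|_*:=|X|/\sqrt m$, where $|X|$ is the Frobenius norm, so that isometries have $|X|_*=1$. Put
\[
\mc D(u):=\int_\Sp|\nabla u|_*^m\dd\sigma,\qquad
\mc V(u):=\int_\Sp\langle u,J(u)\rangle\dd\sigma,\qquad
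J(u):=\partial_{\tau_1}u\wedge\dots\wedge\partial_{\tau_m}u,
\]
where $\tau_1,\dots,\tau_m$ is a positive orthonormal tangent frame. When $\mc V(u)\neq0$, define the deficits
\[
\delta(u):=\frac{\mc D(u)}{|\mc V(u)|^{m/n}}-1,\qquad
\mc E(u):=(1+\delta(u))^{n/m}-1 .
\]
Then $\mc E(u)\geq\delta(u)\geq0$, and the deficits vanish exactly on translates and dilates of M\"obius maps. The following is the main result of \cite{GLZ2}.

\begin{glz}
There is $C_n<\infty$ such that, whenever $\mc V(u)\neq0$,
\begin{equation}\label{eq:GLZ}
\inf_{\phi\in\Mob(\Sp)}\int_\Sp\Big|\frac{\nabla u}{|\mc V(u)|^{1/n}}-\nabla\phi\Big|^{n-1}\dd\sigma\leq C_n\,\mc E(u).
\end{equation}
\end{glz}

The power of $\mc E$ is optimal. However, the proof argues by contradiction and gives no bound on $C_n$. Moreover, for $n\geq4$ the two sides of \eqref{eq:GLZ} are not comparable: a typical smooth perturbation of the identity of size $s$ makes them of order $s^{n-1}$ and $s^2$.

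\subsection{Main results}
We measure gradients through the map $F(X):=|X|_*^{(m-2)/2}X$, familiar from the theory of the $p$-Laplacian, and set
\[
d(u)^2:=\inf_{\phi\in\Mob(\Sp)}\int_\Sp\Big|F\Big(\frac{\nabla u}{|\mc V(u)|^{1/n}}\Big)-F(\nabla\phi)\Big|_*^2\dd\sigma .
\]

\begin{theorem}[Two-sided stability]\label{thm:main}
There is an absolute constant $C$ such that, for all $n\geq3$ and all $u\in W^{1,n-1}(\Sp^{n-1};\R^n)$ with $\mc V(u)\neq0$,
\begin{equation}\label{eq:main}
\frac1{Cn}\,d(u)^2\leq\delta(u)\leq Cn\,d(u)^2 .
\end{equation}
In neither inequality can $n$ be replaced by $o(n)$.
\end{theorem}

By Lemma~\ref{lem:F} below, $d(u)^2$ controls the left-hand side of \eqref{eq:GLZ}. It also controls the squared $L^2$-distance of the gradients, after a M\"obius change of variables. Together with an example, the theorem determines the growth of the constant in \eqref{eq:GLZ}.

\begin{corollary}[The best constant]\label{cor:best}
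The smallest constant $C_n$ in \eqref{eq:GLZ} satisfies $C_n\leq Cn\,(2\sqrt{n-1})^{n-1}$ and, as $n\to\infty$,
\begin{equation}\label{eq:best}
2\sqrt n-\pi-o(1)\leq C_n^{1/(n-1)}\leq2\sqrt n+o(1).
\end{equation}
\end{corollary}

For sphere-valued maps of degree $\pm1$ the factor $n$ disappears.

\begin{theorem}[Sphere-valued maps]\label{thm:sphere}
There is an absolute constant $C$ such that $d(u)^2\leq C\delta(u)$ for all $n\geq3$ and all $u\in W^{1,n-1}(\Sp;\Sp)$ with $|\deg u|=1$.
\end{theorem}

Theorem~\ref{thm:main} requires a result on sets which is of independent interest. Let $B$ be the unit ball. We normalize volume and perimeter so that $\vol(B)=\Per(B)=1$, and we put
\[
\zeta(y):=\min\big\{1,\big||y|^n-1\big|\big\},\qquad
\mc A(E):=\inf_{a\in\R^n}\int_{(E-a)\triangle B}\zeta\dd\vol .
\]

\begin{theorem}[Isoperimetric stability]\label{thm:iso}
There is an absolute constant $C$ such that, for all $n\geq3$ and all $E\subset\R^n$ with $\vol(E)=1$,
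\begin{equation}\label{eq:iso}
\frac18\inf_{a\in\R^n}\vol\big((E-a)\triangle B\big)^2\leq\mc A(E)\leq Cn\,\big(\Per(E)-1\big).
\end{equation}
\end{theorem}

\begin{remark}[Optimality]
Two distant balls of equal size show that the order $n$ in \eqref{eq:iso} is optimal. The upper bound in \eqref{eq:main} shows that, in each dimension, every quantity controlled by $\delta$ is already controlled by $d^2$. Our absolute constants are computable, but the proofs give very poor values and we do not find the best ones. Nor do we determine the bounded term in \eqref{eq:best}.
\end{remark}

For $n=3$, estimate \eqref{eq:GLZ} is due to Luckhaus and Zemas \cite{LZ}. The sphere-valued case was treated in \cite{BMS,HZ,Top} for $n=3$, and in \cite{GLZ1} for all $n$ with an unspecified constant. See \cite{Zh} for recent work on quasiregular maps of domains. The quadratic isoperimetric estimate is due to Fusco, Maggi and Pratelli \cite{FuMP}, and Figalli, Maggi and Pratelli \cite{FiMP} obtained it with a constant polynomial in $n$. With an unspecified constant, the bound for $\mc A(E)$ follows from the work of Fusco and Julin \cite{FJ}. To our knowledge, the optimal order in $n$ was not known. For the Sobolev inequality, the optimal dimensional dependence was found by Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} for $p=2$, and by Zhou and Zou \cite{ZZ} for each fixed $p>1$. In our problem the exponent grows with the dimension and the unknown is vector-valued, so it cannot be rearranged.

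\subsection{Proof of Theorem \ref{thm:iso} and relation to calibrations}
As in \cite{DEFFL}, we first prove a local estimate in a neighbourhood of the ball whose size does not depend on $n$, by treating three ranges of the perturbation separately. We then reach this neighbourhood by a continuous rearrangement, an idea that \cite{DEFFL} takes from Christ \cite{Chr}.

The local estimate starts from a radial vector field, in the spirit of the quantitative calibrations of Hensel and Laux \cite{HL}. In a thin shell around $\Sp$ we use the spectral gap, as in Fuglede's argument \cite{Fug}, and like \cite{HL} we apply it to a height function obtained by integrating along rays. In a wider shell we use the isoperimetric inequality for small subsets of $\Sp$. What lies further out is pulled back to the origin by a radial map, and the Euclidean isoperimetric inequality is applied to its image.

\subsection{Great circles and the proof of Theorem \ref{thm:main}}
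We use neither the compactness theorem of \cite{GLZ2} nor the second variation of the deficit. Let $\mc V(u)=1$ and $\e:=n\delta(u)$. Theorem~\ref{thm:iso} shows that, after a translation, all but $O(\e)$ of the energy lies where $||u|-1|\leq C/n$. There $v:=u/|u|$ is almost conformal and almost injective, and we wish to apply the Poincar\'e inequality to its inverse $h$.

The difficulty is that $h$ is undefined on a set of measure $O(\e)$, whereas we can afford only errors of size $\e/n$. We show that a random great circle avoids this set with probability $1-O(\e)$. We then show that, after a few more circles are discarded, the Poincar\'e inequality holds on the remaining ones \emph{with no loss in the constant}. Its centring condition selects the M\"obius map, by Hersch's argument \cite{Her}. The outcome is that $|\nabla u|_*^{m/2}$ is close to $1$ in $L^2$. We finish by comparing $u$ with its linear part, as was done for sphere-valued maps in \cite{HZ,GLZ1}.

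\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects known facts. Theorem~\ref{thm:iso} is proved in Section~\ref{sec:iso}, and the inequality on great circles in Section~\ref{sec:circles}. Section~\ref{sec:stab} proves \eqref{eq:main}, Theorem~\ref{thm:sphere} and the upper bounds in Corollary~\ref{cor:best}. The examples are in Appendix~\ref{app}.

\subsection{Notation}
The letters $c,C$ denote positive constants that \emph{do not depend on $n$} and may change from line to line. Integrals over subsets of $\Sp$ are taken with respect to $\sigma$, and integrals over subsets of $\R^n$ with respect to $\vol$, unless another measure is shown. We write $P_T:=\nabla\id_\Sp$ and $\Var f:=\int_\Sp|f-\int_\Sp f|^2$. For a given map $u$ we put
\[
\rho:=|\nabla u|_*^m,\qquad J:=J(u),\qquad\text{so that } |J|\leq\rho .
\]
For $y\in\R^n\setminus\{0\}$ we use
\[
r:=|y|,\qquad\omega:=y/r,\qquad t:=r^n,\qquad z:=r^{m/2},
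\]
so that $\mathrm d\vol=\mathrm dt\dd\sigma(\omega)$. A vector $\nu$ at $y$ is split as $\nu=\nu_r\omega+\nu_\top$ with $\nu_\top\perp\omega$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The distance}
Both $d$ and $\delta$ are invariant under similarities of $\R^n$ and under precomposition with M\"obius maps.

\begin{lemma}\label{lem:F}
For all $X,Y$ we have
\[
|X-Y|_*^m\leq2^{m-2}|F(X)-F(Y)|_*^2,\qquad
|Y|_*^{m-2}|X-Y|_*^2\leq4|F(X)-F(Y)|_*^2 .
\]
\end{lemma}

\begin{proof}
Fix $a=|X|_*$ and $b=|Y|_*$. As functions of the cosine of the angle between $X$ and $Y$, the left-hand sides are convex and the right-hand sides are affine. So it suffices to consider the angles $0$ and $\pi$. For the first, use $|a-b|\max\{a,b\}^{m/2-1}\leq|a^{m/2}-b^{m/2}|$. For the second, use $(a+b)^{m/2}\leq2^{m/2-1}(a^{m/2}+b^{m/2})$ and $(a+b)b^{m/2-1}\leq2(a^{m/2}+b^{m/2})$.
\end{proof}

\subsection{Degree and volume}
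For $g\in BV(\R^n)$ let $\Per(g):=|Dg|(\R^n)/\mc H^m(\Sp)$. If $g$ is integer-valued, the coarea formula and the isoperimetric inequality give
\begin{equation}\label{eq:isog}
\Per(g)\geq\Big(\int|g|\Big)^{m/n}.
\end{equation}
We call $(g,\mu,\nu)$ a \emph{triple} if $g\in BV(\R^n;\mathbb Z)$, $\mu$ is a finite measure, both have compact support, $\nu$ is a Borel vector field with $|\nu|\leq1$, and
\begin{equation}\label{eq:div}
\int\langle X,\nu\rangle\dd\mu=\frac1n\int g\,\dv X\qquad\text{for all Lipschitz }X\colon\R^n\to\R^n .
\end{equation}
In particular $\Per(g)\leq\mu(\R^n)$. In the coordinates $(t,\omega)$, identity \eqref{eq:div} reads
\begin{equation}\label{eq:polar}
\partial_tg=-r^{-m}\nu_r\,\mu,\qquad\nabla_\omega g=-nr\,\nu_\top\,\mu .
\end{equation}

A bounded set $E$ of finite perimeter gives a triple, with $g=\one_E$, $\mu$ its normalized perimeter measure and $\nu$ its outer normal. A smooth map $u\colon\Sp\to\R^n$ also gives one: $g$ is the local degree of an extension of $u$ to $B$, and
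\begin{equation}\label{eq:triple}
\mu=u_\#(\rho\sigma),\qquad\nu\mu=u_\#(J\sigma),\qquad\int g=\mc V(u).
\end{equation}
We refer to \cite[Sections 2.2 and 3]{GLZ2} for this, for the continuous extension of $\mc V$ to $W^{1,m}$, and for the inequality $\int|J|\geq|\mc V(u)|^{m/n}$. It follows that $d$ and $\delta$ are continuous on $\{\mc V\neq0\}\subset W^{1,m}$.

\subsection{Analysis on the sphere}
We use four classical facts.

\smallskip
(S1) The first two nonzero eigenvalues of $-\Delta$ on $\Sp$ are $m$ and $2n$. The first eigenspace consists of the linear functions.

\smallskip
(S2) If $f\in L^\infty(\Sp)$ and $-\Delta\psi=f-\int f$, then $\psi\in C^1$ and $\|\nabla\psi\|_\infty\leq2\|f\|_\infty$. This follows by integrating in $s$ the bound
$|\nabla e^{s\Delta}f|\leq\big(\frac{m-1}{e^{2(m-1)s}-1}\big)^{1/2}\|f\|_\infty$ from \cite[Section 4.7]{BGL}.

\smallskip
(S3) If $G\subset\Sp$ and $\sigma(G)=p\leq\frac12$, then the perimeter of $G$ with respect to $\sigma$ is at least $c\sqrt n\,p\sqrt{\log(1/p)}$. This is a consequence of the Gaussian isoperimetric inequality of Bakry and Ledoux \cite[Section 8.5]{BGL}.

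\smallskip
(S4) Let $\Gamma$ be a uniformly random great circle. If $\Sigma\subset\Sp$ is $(m-1)$-rectifiable, Crofton's formula gives
\[
\Pb(\Gamma\cap\Sigma\neq\emptyset)\leq\frac{2\,\mc H^{m-1}(\Sigma)}{\mc H^{m-1}(\Sp^{m-1})}\leq\frac C{\sqrt n}\,\frac{\mc H^{m-1}(\Sigma)}{\mc H^m(\Sp)} .
\]

\section{The isoperimetric inequality in high dimensions}\label{sec:iso}

In this section $(g,\mu,\nu)$ is a triple with $\int g=1$. We write
\[
\delta:=\mu(\R^n)-1,\qquad\e:=n\delta,\qquad A=A(g):=\int|g-\one_B|\,\zeta .
\]
With $Z_0:=\{\frac12<t<2\}$ and $Z:=\{t>\frac14,\ z<4\}\subset\{\frac14<t<64\}$, the tilt of $\nu$ is measured by
\[
S:=n\int_{Z_0}(1-\nu_r)\dd\mu+\frac n4\int_{Z\setminus Z_0}(1-\nu_r)\dd\mu .
\]

\subsection{Two calibration estimates}

\begin{lemma}\label{lem:cal}
We have
\begin{equation}\label{eq:height}
\int\zeta^2\dd\mu\leq\delta+CA .
\end{equation}
Moreover, there is a radial function $k$ with $|k|\leq C\zeta$, with $k=1$ for $t<\frac14$ and $k=m(1-1/r)$ on $Z_0$, such that if $0<A\leq1$ then
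\begin{equation}\label{eq:master}
S+\frac{\log(1/A)}{32}\int_{\{z>4\}}|g|\leq\e+\int(g-\one_B)\,k .
\end{equation}
\end{lemma}

\begin{proof}
For a Lipschitz field $X=\gamma(r)\omega$ put $W(t):=r^m\gamma(r)$. Then \eqref{eq:div} becomes $\int\gamma\nu_r\dd\mu=\int g\,W'(t)$. First take $\gamma=(1-4(t-1)^2)_+$. Then $|W'-m/n|\leq C\zeta$ and $\int_BW'=1$, so $\int\gamma\dd\mu\geq1-CA$. Since $1-\gamma\geq\zeta^2$, this gives \eqref{eq:height}.

\step{Step 1: Pulling back the outer part.}
Fix a smooth function $\Theta$ on $[2,\infty)$ with $\Theta(2)=0$ and $\frac12\leq\Theta'\leq1$, such that $\Theta'=\frac12$ on $[2,4]$ and $\Theta'=1$ on $[5,\infty)$. Put $q:=\Theta(z)/z$. The map $T(y):=q^{2/m}y$ is a diffeomorphism of $\{z>2\}$ onto $\R^n\setminus\{0\}$. It multiplies tangential vectors by $q^{2/m}$ and radial vectors by $q^{2/m-1}\Theta'$. Hence
\[
J_T:=\det\nabla T=q^{1+2/m}\Theta',\qquad
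|(\cof\nabla T)\nu|=q\,\big(q^2\nu_r^2+\Theta'^2|\nu_\top|^2\big)^{1/2}.
\]
Note that $J_T\leq1$, and that $J_T\geq\frac1{32}$ for $z>4$. We set $J_T:=0$ for $z\leq2$.

The function $\tilde g:=g\circ T^{-1}$ satisfies $\int|\tilde g|\leq A$. A point is removable for the perimeter of its level sets. So \eqref{eq:isog} and the bound $A^{-1/n}\geq1+\frac1n\log\frac1A$ give
\begin{equation}\label{eq:outer}
\int_{\{z>2\}}|(\cof\nabla T)\nu|\dd\mu=\Per(\tilde g)\geq\int g\,J_T+\frac{\log(1/A)}{32n}\int_{\{z>4\}}|g| .
\end{equation}

\step{Step 2: The vector field.}
Define $\gamma$ through
\[
W:=\begin{cases}
\frac{m-1}n\,t&\text{if }t\leq\frac14,\\
t^{m/n}&\text{if }t\geq\frac12\text{ and }z\leq2,\\
(1-q^2)\,t^{m/n}&\text{if }z>2,
\end{cases}
\]
with $W$ affine on $[\frac14,\frac12]$. By concavity of $t^{m/n}$ we have $0\leq\gamma\leq1$. Thus $1-\gamma\nu_r\geq\frac12(1-\nu_r)$ everywhere, and $\gamma=1$ on $Z_0$. For $z>2$, the Cauchy--Schwarz inequality gives
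\[
|(\cof\nabla T)\nu|+(1-q^2)\nu_r\leq\big(\nu_r^2+\Theta'^2|\nu_\top|^2\big)^{1/2}\leq1 .
\]
For $2<z<4$ the left-hand side is at most $1-\frac38(1-\nu_r)$. If $\nu_r\geq0$, this follows from the middle term, since $\Theta'=\frac12$. If $\nu_r<0$, the left-hand side is at most $q\leq\frac14$. Therefore
\[
1+\delta\geq\frac Sn+\int g\,W'+\Per(\tilde g).
\]
Put $k:=m-nW'-nJ_T$. Since $\int g=1$ and $\int_B(W'+J_T)=1$, inserting \eqref{eq:outer} gives \eqref{eq:master}.

\step{Step 3: The bound on $k$.}
We have $k=1$ for $t<\frac14$, and $k=-3-2n(2^{1/n}-1)$ for $\frac14<t<\frac12$. For $t>\frac12$ and $z<2$ we have $k=m(1-1/r)$, so $|k|\leq C\zeta$ there. For $z>2$,
\[
k=m(1-1/r)(1-q\Theta')+mq\Theta'(1-q^{2/m})-J_T .
\]
Here $0\leq m(1-1/r)\leq2\log z$, $0\leq1-q\Theta'\leq5/z$ and $0\leq m(1-q^{2/m})\leq2\log(1/q)$. So $|k|\leq C$.
\end{proof}

\subsection{The local estimate}

\begin{proposition}\label{prop:local}
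There are absolute constants $a_*,C>0$ such that every bounded set $E$ with $\vol(E)=1$ and $\mc A(E)\leq a_*$ satisfies $\mc A(E)\leq Cn(\Per(E)-1)$.
\end{proposition}

\begin{proof}
We may assume that $\e=n(\Per(E)-1)\leq a_*$ and $\mc A(E)>0$. We use the triple of $E$. Let $\eta\in(0,\frac14)$ be an absolute constant, to be fixed before $a_*$, and put
\[
Z_1:=\{|t-1|<\eta\},\qquad Z_2:=Z\setminus\overline{Z_1},\qquad Z_3:=\R^n\setminus Z .
\]

\step{Step 1: Choice of the centre.}
Let $\kappa$ be the Lipschitz radial function with $\kappa=0$ on $\Sp$ and $\nabla\kappa=n\one_{Z_1}\omega$. Then $\frac\eta2\zeta\leq|\kappa|\leq2\zeta$, and
\[
\int_{E-a}\kappa-\int_B\kappa=\int_{(E-a)\triangle B}|\kappa| .
\]
This is a $C^1$ function of $a$, and it equals its supremum for large $|a|$. We translate $E$ so that $a=0$ is a minimum point. Then $A\leq\frac4\eta\mc A(E)$, and the function
\[
f(\omega):=\int_{1-\eta}^{1+\eta}(\one_E-\one_B)(t,\omega)\dd t
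\]
satisfies $|f|\leq\eta$ and $\int f(\omega)\,\omega=0$.

Let $M_i:=\vol((E\triangle B)\cap Z_i)$ and $A_1:=\int_{(E\triangle B)\cap Z_1}\zeta$. For small $a_*$ we have $\log(1/A)\geq32$. Since $|k|\leq(1-\eta)^{-2}\zeta$ on $Z_1$, \eqref{eq:master} gives the first of the inequalities
\begin{equation}\label{eq:loc1}
S+M_3\leq\e+(1-\eta)^{-2}A_1+CM_2,\qquad A\leq A_1+M_2+M_3 ,
\end{equation}
and the second is clear.

\step{Step 2: The thin shell.}
Consider $\one_E$ as a function of $t\in(1-\eta,1+\eta)$ on a ray. If it is nonincreasing, the ray contributes exactly $f^2/2$ to $A_1$. Almost every other ray contains an upward jump. By \eqref{eq:polar}, these rays have measure at most $\int_{Z_1}r^{-m}(\nu_r)_-\dd\mu\leq S$, and each contributes at most $\eta^2$. The volume constraint gives $|\int f|\leq M_2+M_3\leq A/\eta$. Hence
\begin{equation}\label{eq:loc2}
A_1\leq\tfrac12\Var f+\eta^2S+\eta^{-2}A^2 .
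\end{equation}

Let $-\Delta\psi=f-\int f$. By (S1) and (S2), $\int|\nabla\psi|^2\leq\frac1{2n}\Var f$ and $|\nabla\psi|\leq2\eta$. The net decrease of $\one_E$ along a ray is at most $1$, so \eqref{eq:polar} gives $\int_{Z_1}|\nabla\psi(\omega)|^2r^{-m}\nu_r\dd\mu\leq\int|\nabla\psi|^2$. Therefore
\[
\int_{Z_1}|\nabla\psi(\omega)|^2r^{-m}\dd\mu\leq\frac{\Var f}{2n}+\frac{8\eta^2S}n .
\]
By \eqref{eq:polar} again, $\Var f=-n\int_{Z_1}r\langle\nabla\psi(\omega),\nu_\top\rangle\dd\mu$. We apply Cauchy--Schwarz, with $|\nu_\top|^2\leq2(1-\nu_r)$ and $r^{m+2}\leq(1+\eta)^2$ on $Z_1$. This gives
\[
(\Var f)^2\leq(1+\eta)^2\big(S\Var f+16\eta^2S^2\big),\qquad\text{so}\qquad\Var f\leq(1+C\eta)S .
\]
We now fix $\eta$ so small that \eqref{eq:loc2} yields $(1-\eta)^{-2}A_1\leq\frac34S+CA^2$. Then \eqref{eq:loc1} gives
\begin{equation}\label{eq:loc3}
A+S\leq C(\e+A^2+M_2).
\end{equation}

\step{Step 3: The intermediate shells.}
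The set $Z_2$ corresponds to two intervals of $t$, each of length at least $\frac12$. For $t$ in them, let $G_t\subset\Sp$ be the slice of $E\triangle B$, and let $p(t):=\sigma(G_t)$. By \eqref{eq:height}, $\mu(Z_2)\leq C(A+\e)$. By \eqref{eq:polar}, the total variation of $p$ on each interval is at most $4\mu(Z_2)$. Also $\int p\dd t=M_2\leq CA$. Hence $p\leq Ca_*$ almost everywhere. Now (S3) and \eqref{eq:polar} give
\[
c\sqrt n\,\Big(\log\frac1{Ca_*}\Big)^{1/2}M_2\leq n\int_{Z_2}r|\nu_\top|\dd\mu
\leq C\big(nS\,\mu(Z_2)\big)^{1/2}\leq C\sqrt n\,(S+A+\e).
\]
For small $a_*$, the terms $A^2$ and $M_2$ in \eqref{eq:loc3} can thus be absorbed. We obtain $A\leq C\e$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:iso}}
Let $E^H$ denote the polarization of $E$ with respect to a half-space $H$. It has the same volume as $E$ and no larger perimeter. Every bounded set can be brought arbitrarily close to a ball in $L^1$ by finitely many polarizations. See \cite{BS} for these facts.

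\begin{proof}[Proof of Theorem \ref{thm:iso}]
For $0<s\leq1$ we have $\vol(E\triangle B)\leq2s+A(\one_E)/s$. Optimizing in $s$, with $A(\one_E)\leq2$, gives the first inequality.

For the second, we may assume by approximation that $E$ is bounded, and by Proposition~\ref{prop:local} that $\mc A(E)>a_*$. The set $E^H$ varies continuously in $L^1$ when $H$ is translated, and it equals $E$ when $E\subset H$. So every polarization of $E$ is joined to $E$ by a continuous path of polarizations of $E$. Concatenating finitely many such paths, we join $E$ to a set with $\mc A<a_*$, through bounded sets of volume $1$ and perimeter at most $\Per(E)$. Since $\mc A$ is continuous in $L^1$, one of these sets has $\mc A=a_*$. Proposition~\ref{prop:local} then gives $a_*\leq Cn(\Per(E)-1)$. As $\mc A(E)\leq2$, the proof is complete.
\end{proof}

\begin{corollary}[Parametric form]\label{cor:param}
Let $u\colon\Sp\to\R^n$ be smooth, with $\mc V(u)=1$ and with $\e=n\delta(u)$ smaller than an absolute constant. After a translation of $u$, its local degree $g$ satisfies $A(g)\leq C\e$, and
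\begin{equation}\label{eq:param}
\int_\Sp\zeta(u)^2\rho\leq C\e,\qquad
\int_{\{\frac12<|u|^n<2\}}\Big(\rho-\Big\langle J,\frac u{|u|}\Big\rangle\Big)\leq C\delta(u).
\end{equation}
\end{corollary}

\begin{proof}
Use the triple \eqref{eq:triple}. Let $a_i:=\vol\{g\geq i\}$ for $i\geq1$, and $b:=\int g_-$. Then $\sum a_i=1+b$, and the coarea formula gives $1+\delta\geq\sum a_i^{m/n}+b^{m/n}$. Since $\sum a_i^{m/n}\geq\max\{1,a_1^{-1/n}\}$, we get $b\leq\delta$ and $1-\e\leq a_1\leq1+\delta$. So $E:=\{g\geq1\}$ satisfies
\[
\int|g-\one_E|=1+2b-a_1\leq2\e,\qquad\Per(E)\leq1+\delta-\sum_{i\geq2}a_i\leq a_1+\delta .
\]
The set $E':=a_1^{-1/n}E$ has volume $1$ and perimeter at most $1+C\delta$. By Theorem~\ref{thm:iso}, $A(\one_{E'})\leq C\e$ after a translation. Passing from $E'$ to $E$ multiplies $t$ by $a_1=1+O(\e)$, so $A(g)\leq C\e$. Now \eqref{eq:param} follows from Lemma~\ref{lem:cal}. (If $A=0$, then $\tilde g=0$ in its proof, and \eqref{eq:master} holds without the logarithmic term.)
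\end{proof}

\section{A Poincar\'e inequality along great circles}\label{sec:circles}

Let $\Gamma$ be a uniformly random great circle. We write $\fint_\Gamma$ for the average over $\Gamma$ and $h'$ for the derivative along $\Gamma$. We write $\Pb(\,\cdot\mid y)$ for the law of the circle through $y$ with a uniformly random unit tangent vector $\tau$.

\subsection{Pruning a family of circles}
The next lemma is modelled on the pruning of expander graphs, see for instance \cite{SW}.

\begin{lemma}\label{lem:prune}
Let $\eta:=\frac1{100}$. There is an absolute constant $p_0>0$ with the following property. If $U\subset\Sp$ is open and $p:=\Pb(\Gamma\not\subset U)\leq p_0$, then there are a Borel family $\mc G$ of great circles contained in $U$ and a Borel set $Q=-Q\subset U$ such that $\Pb(\mc G)\geq1-2p$, $\sigma(Q)\geq1-\eta$, and
\[
\Pb(\mc G\mid y)\geq1-\eta\quad\text{for }y\in Q,\qquad
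\fint_\Gamma\one_Q\geq1-\eta\quad\text{for }\Gamma\in\mc G .
\]
\end{lemma}

\begin{proof}
Let $X,X'$ be independent standard Gaussian vectors in $\R^n$, and let $Y_\theta\in\Sp$ be the direction of $X\cos\theta+X'\sin\theta$. The plane spanned by $X,X'$ meets $\Sp$ in a uniformly random circle $\Gamma$. Given $\Gamma$, each $Y_\theta$ is uniform on $\Gamma$. For $N\subset\Sp$, Nelson's hypercontractive inequality \cite{Nel} gives $\Pb(Y_0\in N,\,Y_\theta\in N)\leq\sigma(N)^{2/(1+|\cos\theta|)}$. By the conditional Jensen inequality,
\begin{equation}\label{eq:sse}
\Ex\Big(\fint_\Gamma\one_N\Big)^2\leq\Ex\Big(\fint_0^{2\pi}\one_N(Y_\theta)\dd\theta\Big)^2\leq\sigma(N)\,\vartheta(\sigma(N)),
\end{equation}
where $\vartheta(s):=\fint_0^{2\pi}s^{(1-|\cos\theta|)/(1+|\cos\theta|)}\dd\theta$. This function does not depend on $n$, and it tends to $0$ as $s\to0$.

Put $\mc B_0:=\{\Gamma\not\subset U\}$ and define two increasing sequences by
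\[
N_i:=\{y:\Pb(\mc B_i\mid y)>\eta\},\qquad
\mc B_{i+1}:=\mc B_0\cup\Big\{\Gamma:\fint_\Gamma\one_{N_i}>\eta\Big\}.
\]
If $\Pb(\mc B_i)\leq2p$, then $\sigma(N_i)\leq2p/\eta$. For small $p_0$, \eqref{eq:sse} then gives
\[
\Pb(\mc B_{i+1})\leq p+2p\,\eta^{-3}\vartheta(2p/\eta)\leq2p .
\]
So these bounds hold for all $i$. Let $\mc G$ and $Q$ be the complements of $\bigcup\mc B_i$ and $\bigcup N_i$. Since $\Sp\setminus U\subset N_0$ and each $N_i$ is symmetric, they have the stated properties.
\end{proof}

\subsection{The inequality}
We need a version of the Poincar\'e inequality which has a remainder term and only linear growth in the derivative.

\begin{proposition}\label{prop:poinc}
There is an absolute constant $c_0\in(0,\frac14]$ such that the increasing functions
\[
\Psi_0(s):=s^2-1-c_0(s-1)^2,\qquad\Psi(s):=\min\{\Psi_0(s),28s\}\qquad(s\geq0)
\]
have the following property. Let $U,\mc G,Q$ be as in Lemma~\ref{lem:prune}. If $h\in W^{1,1}(U;\R^n)$, $|h|\leq1$ and $\int_Qh=0$, then
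\begin{equation}\label{eq:poinc}
\Ex\Big[\one_{\mc G}\fint_\Gamma\Big(\Psi(|h'|)+2(1-|h|^2)\Big)\Big]\geq0 .
\end{equation}
\end{proposition}

\begin{proof}
On almost every $\Gamma\in\mc G$ the map $h$ is absolutely continuous. Write $h=h_0+h_1+h_2$ on $\Gamma$, where the terms collect the Fourier modes of order $0$, of order $1$, and of order at least $2$. Let $\|\cdot\|$ be the normalized $L^2(\Gamma)$-norm, and let $\Ex_{\mc G}[\,\cdot\,]:=\Ex[\one_{\mc G}\,\cdot\,]$.

\step{Step 1: The means are controlled by the high modes.}
We claim that
\begin{equation}\label{eq:means}
\Ex_{\mc G}|h_0|^2\leq\tfrac52\,\Ex_{\mc G}\|h_2\|^2 .
\end{equation}
Let $f(y):=\frac12(h(y)+h(-y))$ on $U\cap(-U)$. Then $\int_Qf=0$. On each circle, $f$ has mean $h_0$ and $\|f-h_0\|\leq\|h_2\|$.

Two independent uniform points $Y,Y'\in\Sp$ determine a uniformly random circle, and given this circle each of them is uniform on it. Hence
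\begin{align*}
4\,\Ex_{\mc G}\|h_2\|^2&\geq\Ex_{\mc G}\big[\one_Q(Y)\one_Q(Y')\,|f(Y)-f(Y')|^2\big]\\
&\geq2\sigma(Q)\int_Q|f|^2-4\int_Q\big(1-\Pb(\mc G\mid y)\big)|f(y)|^2\geq(2-6\eta)\int_Q|f|^2 .
\end{align*}
On $\Gamma\in\mc G$ we have $h_0\fint_\Gamma\one_Q=\fint_\Gamma\one_Qf+\fint_\Gamma(1-\one_Q)(f-h_0)$, so
\[
(1-\eta)|h_0|\leq\|\one_Qf\|+\sqrt\eta\,\|h_2\| .
\]
Also $\Ex_{\mc G}\|\one_Qf\|^2\leq\int_Q|f|^2$. By Minkowski's inequality, \eqref{eq:means} holds with the constant $(1-\eta)^{-2}\big(\sqrt{4/(2-6\eta)}+\sqrt\eta\big)^2<2.41$.

\step{Step 2: Wirtinger's inequality by duality.}
For $X\in\R^n$ let
\[
\Lambda(|X|):=\sup_{|Y|\leq14}\big(2\langle X,Y\rangle-|Y|^2\big),\qquad\text{so that}\quad\Lambda(s)=s^2-(s-14)_+^2\leq28s .
\]
On $\Gamma$, let $\xi$ be the function with mean zero and $-\xi'=h_1+4h_2$. Then $|\xi|\leq\pi\|\xi'\|\leq4\pi<13$. Moreover $\xi=h_1'+\xi_2$, where $\xi_2\perp h_1'$ and $\|\xi_2\|\leq2\|h_2\|$. In the supremum we take $Y$ to be $\xi$ plus the projection of $h'-\xi$ onto the closed unit ball. With $\mc R:=\fint_\Gamma\min\{1,|h'-\xi|^2\}$, this gives
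\[
\fint_\Gamma\Lambda(|h'|)\geq2\fint_\Gamma\langle h',\xi\rangle-\|\xi\|^2+\mc R\geq\|h_1\|^2+4\|h_2\|^2+\mc R .
\]
By \eqref{eq:means} it follows that
\begin{equation}\label{eq:wirt}
\Ex_{\mc G}\Big[\fint_\Gamma\Lambda(|h'|)-\|h\|^2\Big]\geq\Ex_{\mc G}\big[\mc R+\tfrac12\|h_2\|^2\big].
\end{equation}

Since $h_1'$ is a translate of $h_1$, we have $\big\||\xi|-1\big\|\leq\big\|1-|h|\big\|+|h_0|+3\|h_2\|$. Therefore
\[
\fint_\Gamma\min\{1,(|h'|-1)^2\}\leq C\big(\mc R+|h_0|^2+\|h_2\|^2+1-\|h\|^2\big).
\]
Combining this with \eqref{eq:means} and \eqref{eq:wirt}, we obtain \eqref{eq:poinc} with $\Lambda(s)-1-c\min\{1,(s-1)^2\}$ in place of $\Psi(s)$. This function is at most $\Psi(s)$ when $c_0$ is small.
\end{proof}

\section{Quantitative stability}\label{sec:stab}

\subsection{Reduction to an estimate for the energy density}

\begin{lemma}\label{lem:linear}
Let $u\in W^{1,m}(\Sp;\R^n)$ with $|\mc V(u)|=1$, and let $\e\geq0$ be such that
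\[
\delta(u)\leq\e,\qquad\int(\sqrt\rho-1)^2\leq\e,\qquad\Var u\geq1-\e .
\]
Then $\int|F(\nabla u)-OP_T|_*^2\leq C\e$ for some $O\in\mathrm O(n)$.
\end{lemma}

\begin{proof}
Let $x\mapsto Lx$ be the projection of $u$ onto the linear maps. Since $\int|\nabla u|_*^2\leq\mc D(u)^{2/m}\leq1+\e$, (S1) gives
\begin{equation}\label{eq:lin}
\int|\nabla u-LP_T|_*^2\leq2\Big(\int|\nabla u|_*^2-\Var u\Big)\leq4\e .
\end{equation}

Let $\Xi(X):=\sum_{i=1}^m(s_i(X)-1)^2$, where the $s_i$ are the singular values. This is the squared distance from $X$ to the linear isometries. By the arithmetic-geometric mean inequality,
\[
\tfrac1m\Xi(\nabla u)\leq(\rho^{1/m}-1)^2+2\big(\rho^{1/m}-|J|^{1/m}\big)\leq C(\sqrt\rho-1)^2+C(\rho-|J|).
\]
For the last step, consider $\rho\geq\frac14$ and $\rho<\frac14$ separately. Since $\int(\rho-|J|)\leq\delta(u)$, we obtain from \eqref{eq:lin} that $\int\Xi(LP_T)\leq Cm\e$.

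Write $L=OH$, with $O\in\mathrm O(n)$ and $H$ symmetric with eigenvalues $\alpha_1\geq\dots\geq\alpha_n\geq0$. The singular values of $H|_{x^\perp}$ interlace the $\alpha_i$. Hence $\Xi(LP_T)\geq\sum_{i=2}^{n-1}(\alpha_i-1)^2$ at every $x$.

It remains to bound $\beta:=\max_i|\alpha_i-1|$. Let $e$ be a corresponding unit eigenvector. The set of $x$ with $\langle x,e\rangle^2\leq\frac18$ has measure at least $1/\sqrt8$. For such $x$ there is a unit vector $\tau\perp x$ with $\langle\tau,e\rangle^2\geq\frac78$. If $He=(1+\beta)e$, then $|H\tau|\geq\langle H\tau,\tau\rangle\geq1+\frac34\beta$. If $He=(1-\beta)e$, then $|H\tau|^2\leq\frac78(1-\beta)^2+\frac18(1+\beta)^2\leq1-\frac\beta2$. In both cases $\Xi(LP_T)\geq\beta^2/16$ at $x$. Altogether,
\[
\int|(L-O)P_T|_*^2=\frac1n\sum_{i=1}^n(\alpha_i-1)^2\leq C\e .
\]
We conclude by \eqref{eq:lin} and the bound $|F(\nabla u)-\nabla u|_*=|\sqrt\rho-\rho^{1/m}|\leq|\sqrt\rho-1|$.
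\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{thm:main}}
By density and invariance, we may assume that $u$ is real-analytic and $\mc V(u)=1$. Write $\delta=\delta(u)$ and $\e=n\delta$. Since $d(u)^2\leq4+2\delta$, we may assume that $\e$ is smaller than an absolute constant. We translate $u$ as in Corollary~\ref{cor:param}.

Where $u\neq0$, put
\[
v:=\frac u{|u|},\qquad J_v:=\det\nabla v=|u|^{-m}\langle J,v\rangle,\qquad\tilde\rho:=|u|^{-m}\rho .
\]
Then $|J_v|\leq|\nabla v|_*^m\leq\tilde\rho$. The analytic function $\langle u,J\rangle$ has integral $1$, so $J_v\neq0$ almost everywhere.

\step{Step 1: Most great circles are covered with degree one.}
For $s\in(\frac14,\frac12)$ let $\Omega_s:=\{\zeta(u)<s\}$ and $\Sigma_s:=v(\{\zeta(u)=s\})$. By \eqref{eq:polar} and \eqref{eq:triple},
\[
\deg(v,\Omega_s;\omega)=g(1-s,\omega)-g(1+s,\omega)\qquad\text{for a.e. }(s,\omega).
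\]
Hence $\int_{1/4}^{1/2}\int_\Sp|\deg(v,\Omega_s;\cdot)-1|\dd\sigma\dd s\leq4A(g)\leq C\e$.

Let $J_\top:=J-\langle J,v\rangle v$, so that $|J_\top|^2\leq2\rho(\rho-\langle J,v\rangle)$. Use a frame whose first vector is parallel to $\nabla|u|$. Then $|J_\top|$ is seen to be $|u|^{m-1}\big|\nabla|u|\big|$ times the $(m-1)$-dimensional Jacobian of $v$ along the level set of $|u|$. The coarea formula for $|u|^n$, the Cauchy--Schwarz inequality and \eqref{eq:param} therefore give
\[
\int_{1/4}^{1/2}\frac{\mc H^{m-1}(\Sigma_s)}{\mc H^m(\Sp)}\dd s
\leq n\int_{\{\frac14<\zeta(u)<\frac12\}}|u|\,|J_\top|\leq Cn\sqrt{\e\delta}=C\sqrt n\,\e .
\]

We fix $s$ for which both integrands are at most three times their means, and for which $1\pm s$ are regular values of $|u|^n$. Put $\Omega:=\Omega_s$ and
\[
U:=\{y\in\Sp\setminus\Sigma_s:\deg(v,\Omega;y)=1\}.
\]
This set is open. The degree is constant on each circle that misses $\Sigma_s$, so (S4) gives $\Pb(\Gamma\not\subset U)\leq C\e$. Let $\mc G$ and $Q$ be given by Lemma~\ref{lem:prune}, and let $\theta(y):=\Pb(\mc G\mid y)$. Using \eqref{eq:param} and $\int_\Omega J_v=\int\deg(v,\Omega;\cdot)$, we have
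\begin{equation}\label{eq:step1}
\int_\Sp(1-\theta)\leq C\e,\qquad\int_\Omega(\tilde\rho-J_v)\leq C\delta,\qquad\int_\Omega\tilde\rho\leq1+C\e .
\end{equation}

\step{Step 2: The inverse map and the choice of the M\"obius map.}
For $\phi\colon\Sp\to\R^n$ and regular values $y\in U$ of $v|_\Omega$, let
\[
(v_*\phi)(y):=\sum_{x\in\Omega,\ v(x)=y}\sgn J_v(x)\,\phi(x).
\]
Let $\Pi$ be the nearest-point projection onto $\overline B$. For $a\in\overline B$ put $\phi_a(x):=a+(1-|a|^2)\frac{x+a}{|x+a|^2}$. This is an orientation-preserving M\"obius map if $|a|<1$, and the constant $a$ if $|a|=1$. The map $a\mapsto\sigma(Q)^{-1}\int_Q\Pi(v_*\phi_a)$ is continuous on $\overline B$. It is the identity on $\partial B$, because the degree is $1$ on $Q$. So it vanishes at some $a\in B$.

We replace $u$ by $u\circ\phi_a^{-1}$ and $\Omega$ by $\phi_a(\Omega)$. This changes neither $U,\mc G,Q$ nor any of the estimates above. Now $h:=\Pi(v_*\id)$ satisfies $\int_Qh=0$.

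For a smooth tangent field $\xi$ with compact support in $U$, the area formula and Piola's identity give
\[
\int_U(v_*\id)\dv\xi=\int_\Omega x\,(\dv\xi)(v)\,J_v=-\int_\Omega P_T(\nabla v)^{-1}\xi(v)\,J_v .
\]
The last step uses $J_v\neq0$ a.e. By the area formula again, $v_*\id$ and $h$ belong to $W^{1,1}(U)$, and
\begin{equation}\label{eq:gradh}
|\nabla h(y)\tau|\leq\sum_{x\in\Omega,\ v(x)=y}|(\nabla v(x))^{-1}\tau|\qquad\text{for a.e. }y\in U\text{ and all }\tau\in T_y\Sp .
\end{equation}
Proposition~\ref{prop:poinc} now states that
\begin{equation}\label{eq:Ipos}
\int_U\mc I\geq0,\qquad\text{where}\quad
\mc I(y):=\Ex\big[\one_{\mc G}\big(\Psi(|\nabla h(y)\tau|)+2(1-|h(y)|^2)\big)\,\big|\,y\big].
\end{equation}

\step{Step 3: Irregular points.}
Call $x\in\Omega\cap v^{-1}(U)$ \emph{regular} if $0<\tilde\rho(x)\leq2J_v(x)$ and $x$ is the only preimage of $v(x)$ in $\Omega$. Let $R$ be the set of regular points, and let $I:=(\Omega\cap v^{-1}(U))\setminus R$.

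Where $\tilde\rho>2J_v$ we have $\tilde\rho\leq2(\tilde\rho-J_v)$. If a regular value in $U$ has several preimages, then $J_v<0$ at no fewer than a third of them, because the degree is $1$. So the integral of $|J_v|$ over all such preimages is at most $3\int_\Omega(J_v)_-\leq3\int_\Omega(\tilde\rho-J_v)$. By \eqref{eq:step1},
\begin{equation}\label{eq:irr}
\sigma\big(U\setminus v(R)\big)\leq\int_I\tilde\rho\leq C\delta,\qquad\text{and hence}\qquad\sigma(v(R))\geq1-C\e .
\end{equation}
Maclaurin's inequality gives $|J_v|\,|(\nabla v)^{-1}|_*\leq|\nabla v|_*^{m-1}\leq\tilde\rho^{\,1-1/m}$. Young's inequality gives $28\,\tilde\rho^{\,1-1/m}\leq28^2\tilde\rho+\frac1m$. With $\Psi(s)\leq28s$, \eqref{eq:gradh} and the area formula, we obtain
\begin{equation}\label{eq:Iirr}
\int_{U\setminus v(R)}\mc I\leq28\int_I\tilde\rho^{\,1-1/m}+C\delta\leq\frac{1-\sigma(R)}m+C\delta .
\end{equation}

\step{Step 4: Regular points.}
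Let $x\in R$ and $y=v(x)$. Put
\[
j:=\frac1{J_v(x)},\qquad\lambda:=j^{1/m},\qquad K:=\frac{\tilde\rho(x)}{J_v(x)}\in[1,2],\qquad
\Phi(j):=2(j-1)-2c_0(\sqrt j-1)^2 .
\]
We claim that, for almost every such $y$,
\begin{equation}\label{eq:Ireg}
\mc I(y)\leq\frac{\Phi(j)}m+C(K-1)+\frac Cm\big(1-\theta(y)\big).
\end{equation}

The singular values $s_i$ of $\lambda\nabla v(x)$ have product $1$, and $\sum s_i^2\leq mK^{2/m}\leq m+2(K-1)$. Thus $\sum(s_i^2-1-\log s_i^2)\leq2(K-1)\leq2$. It follows that $c\leq s_i\leq C$ and $\sum(s_i-1)^2\leq C(K-1)$. Since $\sum\log s_i=0$, also $\sum(s_i^{-2}-1)\leq C(K-1)$.

Let $b:=\lambda^{-1}|(\nabla v(x))^{-1}\tau|$, where $\tau$ is a uniformly random unit vector in $T_y\Sp$. Then $b^2-1=\langle M\tau,\tau\rangle$, where $M$ is symmetric with eigenvalues $s_i^{-2}-1$. Hence
\[
\Ex[b^2-1]=\frac{\tr M}m\leq\frac{C(K-1)}m,\qquad
\Ex[(b^2-1)^2]\leq\frac{|M|^2}m\leq\frac{C(K-1)}m .
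\]
Applying Cauchy--Schwarz on the complement of $\mc G$, we get
\begin{equation}\label{eq:b}
\Ex[\one_{\mc G}(b^2-1)\mid y]\leq C(K-1)+\frac{1-\theta(y)}m .
\end{equation}

As $|h(y)|=1$, \eqref{eq:gradh} gives $\mc I(y)\leq\Ex[\one_{\mc G}\Psi(\lambda b)\mid y]$. If $\lambda$ exceeds a large absolute constant $\lambda_0$, then $\mc I(y)\leq C\lambda\leq\lambda^m/m\leq\Phi(j)/m$, and \eqref{eq:Ireg} holds.

Suppose that $\lambda\leq\lambda_0$, and write $\Psi_0(s)=(1-c_0)(s^2-1)+2c_0(s-1)$. We have
\[
2(b-1)\leq b^2-1,\qquad\lambda^2-1\leq\tfrac2m(j-1),\qquad\lambda-1\leq\tfrac2m(\sqrt j-1).
\]
These inequalities give
\[
\Psi_0(\lambda b)\leq\frac{\Phi(j)}m+\big((1-c_0)\lambda^2+c_0\lambda\big)(b^2-1).
\]
Since $\Phi\geq-4$, we have $\theta\Phi\leq\Phi+4(1-\theta)$. So \eqref{eq:Ireg} follows from \eqref{eq:b}.

We integrate \eqref{eq:Ireg} over $v(R)$ and change variables by $y=v(x)$. By \eqref{eq:step1} and \eqref{eq:irr},
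\[
m\int_{v(R)}\mc I\leq2\big(\sigma(R)-1\big)-2c_0\int_R\big(1-\sqrt{J_v}\big)^2+C\e .
\]
Adding $m$ times \eqref{eq:Iirr} and using \eqref{eq:Ipos}, we arrive at
\begin{equation}\label{eq:key}
\sigma(\Sp\setminus R)+2c_0\int_R\big(1-\sqrt{J_v}\big)^2\leq C\e .
\end{equation}

\step{Step 5: Conclusion.}
We have $\int_R\tilde\rho\geq\sigma(v(R))\geq1-C\e$. By \eqref{eq:step1} on $\Omega\setminus R$ and by \eqref{eq:param} outside $\Omega$, it follows that $\int_{\Sp\setminus R}\rho\leq C\e$. On $R$,
\[
\big(\sqrt\rho-\sqrt{\tilde\rho}\big)^2\leq C\zeta(u)^2\rho,\qquad
\big(\sqrt{\tilde\rho}-\sqrt{J_v}\big)^2\leq\tilde\rho-J_v .
\]
Together with \eqref{eq:key}, \eqref{eq:step1} and \eqref{eq:param}, these bounds yield
\begin{equation}\label{eq:hell}
\int_\Sp(\sqrt\rho-1)^2\leq C\e,\qquad\text{and then}\qquad\int_\Sp\zeta(u)^2(1+\rho)\leq C\e .
\end{equation}

It remains to bound the variance. Since $\int_R\rho\geq1-C\e$, estimates \eqref{eq:step1} and \eqref{eq:hell} and the Cauchy--Schwarz inequality give
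\[
\int_R(1-|u|^{-m})=\int_R(\rho-\tilde\rho)+\int_R(1-|u|^{-m})(1-\rho)\geq-C\e .
\]
By convexity $|u|^2\geq1+\frac2m(1-|u|^{-m})$, so $\int_R|u|^2\geq1-C\e$. Moreover
\[
\Big|\int_Ru\Big|\leq\int_R\zeta(u)+\int_R|1-J_v|+\Big|\int_{v(R)}y\Big|\leq C\sqrt\e .
\]
Hence $\Var u\geq\int_R|u|^2-\sigma(R)^{-1}|\int_Ru|^2\geq1-C\e$. Lemma~\ref{lem:linear} now gives $d(u)^2\leq C\e$. \qed

\medskip
The upper bounds in Corollary~\ref{cor:best} follow from this estimate, Lemma~\ref{lem:F} and $\delta\leq\mc E$.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
By the estimate just proved, we may assume that $m\geq4$. We have $|\mc V(u)|=|\deg u|=1$. After precomposition with a M\"obius map, $\int u=0$; see \cite[Section 2.2]{GLZ1}. Thus $\Var u=1$. By (S1) and Jensen's inequality, $1\leq\int\rho^{2/m}\leq(\int\sqrt\rho)^{4/m}$. Hence $\int(\sqrt\rho-1)^2\leq\delta(u)$, and Lemma~\ref{lem:linear} applies with $\e=\delta(u)$.
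\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{thm:main}}
By density and invariance, it suffices to show that $\delta(u)\leq Cn\beta$ when $u$ is smooth, $|\mc V(u)|=1$, $\int u=0$ and $\beta:=\int|F(\nabla u)-P_T|_*^2$. Since $\mc D(u)\leq2\beta+2$, we may assume that $\beta\leq1$. Put $w:=u-\id$. By (S1) and Lemma~\ref{lem:F},
\[
\int|w|^2\leq\int|\nabla w|_*^2\leq4\beta,\qquad\int(\sqrt\rho-1)^2\leq\beta .
\]

Where $\rho>0$, let $M:=P_T^t\nabla u/|\nabla u|_*$ and $\kappa:=m-\tr M$. Then
\[
\langle J,x\rangle=\rho\det M,\qquad|M-I_m|^2\leq2\kappa,\qquad\rho\kappa\leq2m\,|F(\nabla u)-P_T|_*^2 .
\]
We have $\det M\geq1-16\kappa$. For $\kappa\geq\frac18$ this holds because $|\det M|\leq1$. For $\kappa<\frac18$, the power series of the logarithm gives $\log\det M\geq-\kappa-|M-I_m|^2\geq-3\kappa$. Consequently $\int(\rho-\langle J,x\rangle)\leq Cn\beta$. Note also that $|J-\rho x|^2\leq2\rho(\rho-\langle J,x\rangle)$.

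Let $\Pi_2$ be the nearest-point projection onto $2\overline B$, and put $\tilde w:=\Pi_2(u)-\id$. Then $|\tilde w|\leq\min\{3,|w|\}$, so $\int(1+\rho)|\tilde w|^2\leq C\beta$. Also $|\tilde w-w|\leq|w|^2$. By Cauchy--Schwarz,
\begin{align*}
\int\langle\Pi_2(u),J\rangle
&=\int\langle x,J\rangle+\int\langle\tilde w,J-\rho x\rangle+\int(\rho-1)\langle\tilde w,x\rangle+\int\langle\tilde w,x\rangle\\
&\geq\mc D(u)-Cn\beta+\int\langle w,x\rangle .
\end{align*}
Integration by parts gives $2\int\langle w,x\rangle=\int(\rho^{2/m}-1-|\nabla w|_*^2)$. This is at least $-C\beta$, because $\rho^{2/m}-1\geq\frac2m(\rho-1)-C(\sqrt\rho-1)^2$ and $\int\rho\geq1$.

On the other hand, $0\leq\dv\Pi_2\leq n$, and $\dv\Pi_2=n$ in $2B$. So \eqref{eq:div} gives $\int\langle\Pi_2(u),J\rangle\leq1+\int_{\{r>2\}}|g|$. Bounding the outer trace of $g$ on $\{r=2\}$ by its variation along rays, we get
\[
\Per(g\one_{\{r>2\}})\leq2\mu(\{r>2\})\leq2\int\rho|\tilde w|^2\leq C\beta .
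\]
By \eqref{eq:isog}, $\int_{\{r>2\}}|g|\leq C\beta$. Hence $\mc D(u)\leq1+Cn\beta$. \qed

\appendix

\section{Optimality of the constants}\label{app}

\subsection{The lower bound in \eqref{eq:main}}
Let $\phi_i$ be orientation-preserving M\"obius maps that converge to a constant $p$ in $C^1_{\rm loc}(\Sp\setminus\{e_n\})$. Let $\chi$ be a cutoff function supported in $\{x_n>0\}$ and equal to $1$ near $e_n$. Let $O$ be the reflection in $e_n^\perp$, and put
\[
w_i:=\chi\,(\phi_i-p),\qquad u_i:=w_i+O\circ w_i\circ O .
\]
The two summands have disjoint supports, and $w_i-(\phi_i-p)\to0$ in $W^{1,m}$. Hence $\mc D(u_i)\to2$ and $\mc V(u_i)\to2$, so $\delta(u_i)\to2^{1/n}-1\leq1/n$.

The energy measures of $u_i/\mc V(u_i)^{1/n}$ converge to two atoms of mass $2^{-m/n}\geq\frac12$. A weak limit of energy measures of M\"obius maps has at most one atom. Therefore $\liminf d(u_i)^2\geq\frac12$.

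\subsection{The upper bound in \eqref{eq:main}}
Let $u(x)=Lx$ with $L=\mathrm{diag}(e^s,e^{-s},1,\dots,1)$. Then $\mc V(u)=1$, and Jensen's inequality gives $\delta(u)\geq(|L|^2/n)^{m/2}-1\geq s^2$. As $s\to0$,
\[
\int|\nabla u-P_T|_*^2=\frac{2s^2}n+o(s^2),\qquad\sqrt\rho-1=-\frac s2(x_1^2-x_2^2)+o(s).
\]
Since $|F(\nabla u)-\nabla u|_*\leq|\sqrt\rho-1|$, we get $d(u)^2\leq Cs^2/n$ for small $s$.

\subsection{The lower bound in \eqref{eq:best}}
Let $\ell:=\pi/\sqrt{m-1}$. Define a Lipschitz map $f\colon\R^m\to\R^m$ by
\[
f(x):=\begin{cases}
x&\text{if }|x|\geq1,\\
\cos\big(\sqrt{m-1}\,\log|x|\big)\,x/|x|&\text{if }e^{-\ell}\leq|x|\leq1,\\
-e^{\ell}x&\text{if }|x|\leq e^{-\ell}.
\end{cases}
\]
On the annulus, $|\nabla f|_*^2=\frac{m-1}m|x|^{-2}$. So the averages over the unit ball of $\R^m$ satisfy
\[
\fint|\nabla f|_*^m\leq1+m\ell,\qquad\fint|\nabla f-I_m|_*^m\geq(1+e^{-\ell})^m ,
\]
where the second bound comes from the inner ball alone.

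Transfer the map $sf(\cdot/s)$ to $\Sp$ by stereographic projection. We obtain maps $u_s\colon\Sp\to\Sp$ of degree one, equal to the identity outside a cap of measure $\sigma_s$. As $s\to0$ we have $\sigma_s\to0$ and $\mc E(u_s)\leq\sigma_s(n\ell+o(1))$.

Let $\phi_s$ attain the infimum in \eqref{eq:GLZ} up to $o(\sigma_s)$. Then $\nabla\phi_s\to P_T$ in $L^m$. So the M\"obius maps $\phi_s$ do not concentrate, and they converge to the identity in $C^1$. Integrating over the cap, we find
\[
\int|\nabla u_s-\nabla\phi_s|^m\geq m^{m/2}\sigma_s\big((1+e^{-\ell})^m-o(1)\big).
\]
Therefore
\[
C_n^{1/m}\geq\sqrt m\,(1+e^{-\ell})\,(n\ell)^{-1/m}=2\sqrt n-\pi-o(1)\qquad\text{as }n\to\infty .
\]
This completes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:best}.

\end{document}
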